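\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ep}{\epsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\en}{\mathcal E}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Mod}{Mod}

\title{Diffusion driven by the Gaussian free field:\\ resistance, scaling limit, and conformal covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the planar diffusion with drift $\gamma\nabla h$, where $h$ is a regularized Gaussian free field. It is the continuum form of the random walk with conductances $e^{\gamma h}$. For every $\gamma>0$ we prove that effective resistances and harmonic measures converge in probability when the regularization is removed. No normalization is needed, and the limit is a conformally covariant energy form determined by $h$. For $\gamma\in(0,2)$ we prove that the diffusion itself has a quenched scaling limit, with time scaling as the power $2+\gamma^2/2$ of space. The earlier results we know of give exponents for all $\gamma$ (Biskup, Ding and Goswami) and tightness for small $\gamma$ (Ding and Wang).

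Tightness comes from a contraction estimate which exploits insulating circuits at many scales. Uniqueness of the limit comes from planar duality and the Cameron--Martin zero-one law.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Gwynne and Miller \cite{GM1} point to two kinds of discretization of Liouville quantum gravity (LQG) on which one can run a random walk. The first is a random planar map. For several such maps, \cite{GM1,GH} determine the spectral dimension, the resistance and the displacement up to lower order factors. The second is the square lattice with conductances given by the exponential of a discrete Gaussian free field (GFF). For this model Biskup, Ding and Goswami \cite{BDG} proved that the spectral dimension is $2$, that the resistance at scale $N$ is $N^{o(1)}$, and that the mean exit time from a box of side $N$ is $N^{\psi+o(1)}$, for an explicit $\psi>2$ predicted in physics \cite{CL}.

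The question behind these exponents is whether the walk has a scaling limit. On planar maps the candidate is Liouville Brownian motion, a time change of planar Brownian motion. Convergence is known for mated-CRT maps \cite{GMS,BG}, and recent preprints treat spanning-tree weighted and FK--Ising maps \cite{Hol,OAI}.

For the second kind of walk the field acts on the path at every scale, so the limit has to be a new process. To our knowledge it has not been constructed for any $\gamma>0$. The strongest result we know is that of Ding and Wang \cite{DW}, who proved tightness for a lattice approximation when $\gamma$ is small.

In this paper we construct the limit for the white-noise regularization of the model. We obtain:
\begin{itemize}
\item convergence of resistances and harmonic measures for every $\gamma>0$ (Theorem~\ref{thm-res});
\item convergence of the diffusion, with its time parameter, for $\gamma<2$, which is the whole range in which its reversible measure has a non-trivial limit under the usual normalization (Theorem~\ref{thm-diff});
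\item conformal covariance of the limit (Theorem~\ref{thm-form}).
\end{itemize}

\subsection{The model}

Let $W$ be a white noise on $\C\times(0,\infty)$. Fix a smooth radial function $\kappa\ge0$ supported in $\{|z|<1/2\}$ with $\int\kappa^2=1$, and set
\[
\phi_{a,b}(z):=\int_a^b\!\!\int_\C s^{-3/2}\kappa\Big(\frac{z-w}{s}\Big)W(dw,ds),
\]
with $\phi_{a,b}:=0$ if $a\ge b$. The distribution $h:=\phi_{0,1}$ differs by a smooth function from a whole-plane GFF with covariance $-\log|z-w|$. Fix $\gamma>0$ and let
\[
\phi_\ep:=\phi_{\ep,1},\qquad \sigma_\ep:=e^{\gamma\phi_\ep},\qquad dX^\ep_t=\gamma\nabla\phi_\ep(X^\ep_t)\,dt+\sqrt2\,dB_t .
\]
The generator of $X^\ep$ is $\sigma_\ep^{-1}\nabla\cdot\sigma_\ep\nabla$, so $\sigma_\ep$ is the conductivity. We write $P^\ep_x$ and $E_x^\ep$ for the law and expectation of $X^\ep$ started from $x$, given $W$.

\begin{defn}
A \emph{condenser} is a pair $(A,O)$, with $O$ bounded and open and $A\subset O$ non-empty and compact, such that the connected components of $A$ and of $\C\setminus O$ have diameters bounded away from zero. It is \emph{dyadic} if $A$ is a finite union of closed dyadic squares and $O$ is the interior of such a union. A \emph{cutoff} for $(A,O)$ is a continuous function equal to $1$ on $A$ and to $0$ off $O$.
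\end{defn}

The limit has no pointwise conductivity, so we describe it by its energy measures.

\begin{defn}\label{def-medium}
A \emph{medium} consists of a linear space $\D\subset C_c(\C)$ and a symmetric bilinear map $\Gamma$ from $\D\times\D$ to finite signed measures, with $\Gamma(u):=\Gamma(u,u)\ge0$. We write $\en(u,w)$ and $\en(u)$ for the total masses, and require the following.
\begin{enumerate}
\item $\D$ contains a cutoff for every condenser.
\item If $F\in C^1(\mathbb R^d)$, $F(0)=0$ and $u=(u_1,\dots,u_d)\in\D^d$, then $F(u)\in\D$ and $\Gamma(F(u),w)=\sum_i\partial_iF(u)\Gamma(u_i,w)$.
\item If $u_n\in\D$ have bounded energy and a common compact support, and $u_n\to u$ uniformly, then $u\in\D$ and $\en(u)\le\liminf\en(u_n)$.
\end{enumerate}
The \emph{capacity} $\cp(A,O)$ is the infimum of $\en$ over cutoffs, and a minimizer is a \emph{potential}. A function $u$ is \emph{harmonic} in an open set $V$ if $\en(u,w)=0$ for every $w\in\D$ with support in $V$.
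\end{defn}

A positive continuous function $\sigma$ defines the medium $\D=H^1\cap C_c$, $\Gamma(u,w)=\sigma\nabla u\cdot\nabla w\,dz$. We write $\cp_\sigma$ for its capacity and $\cp_\ep:=\cp_{\sigma_\ep}$. Then $1/\cp_\ep(A,O)$ is the effective resistance from $A$ to $\partial O$.

\begin{defn}\label{def-conv}
Given media $\Gamma_n$, a sequence $u_n\in\D_n$ is \emph{tame} if it has bounded energy and a common compact support and converges uniformly. We write $\Gamma_n\to\Gamma$ if two conditions hold. First, whenever $u_n\to u$ is tame along a subsequence, $u\in\D$ and $\en(u)\le\liminf\en_n(u_n)$ along it. Second, each $u\in\D$ has a \emph{recovery sequence}, i.e., a tame sequence $u_n\to u$ with $\en_n(u_n)\to\en(u)$.
\end{defn}

This is De Giorgi's variational convergence \cite{DM} for the uniform topology.

\subsection{Main results}

\begin{thm}\label{thm-res}
Let $\gamma>0$.
\begin{enumerate}
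\item For every condenser, $\cp_\ep(A,O)$ converges as $\ep\to0$ to a random variable in $(0,\infty)$. The capacity and its reciprocal converge in $L^p$ for every $p<\infty$.
\item Let $D$ be a Jordan domain, $\tau_D$ the exit time from $D$, and $g\in C(\partial D)$. Then $x\mapsto E_x^\ep[g(X^\ep_{\tau_D})]$ converges in probability, uniformly on $\overline D$.
\end{enumerate}
\end{thm}

For $\gamma<2$ the measures $m_\ep:=\ep^{\gamma^2/2}\sigma_\ep\,dz$ converge a.s.\ to the LQG measure $m$, which has full support, and $m_\ep(\{|z|<1\})$ is bounded in $L^q$ for $q<4/\gamma^2$ \cite{Kah}. Let
\[
Y^\ep_t:=X^\ep_{\ep^{-\gamma^2/2}t}.
\]

\begin{thm}\label{thm-diff}
Let $\gamma\in(0,2)$ and let $D$ be a Jordan domain. There is a random Feller process $Y$ on $D$, with continuous paths and symmetric with respect to $m$, such that for each $x\in D$ the quenched law of $Y^\ep$, started from $x$ and killed on exiting $D$, converges in probability to that of $Y$. The mean exit time of $Y^\ep$ converges in probability to a limit in $(0,\infty)$.
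\end{thm}

Here paths take values in the one-point compactification of $D$, with the local uniform topology. By scaling, for the diffusion in the potential $\gamma\phi_{1,N}$, the quenched mean exit time from the disk of radius $N$ divided by $N^{2+\gamma^2/2}$ converges in law to a positive finite limit. For this model, that removes the $o(1)$ from the exponent of \cite{BDG}.

\begin{thm}\label{thm-form}
Let $\gamma>0$. There is a random medium $\Gamma$ with the following properties.
\begin{enumerate}
\item Every sequence $\ep\to0$ has a subsequence along which a.s.\ $e^{f}\sigma_\ep\to e^{f}\Gamma$ for all continuous $f$. The limits in Theorem~\ref{thm-res} are the capacities and harmonic functions of $\Gamma$.
\item $\Gamma$ is a.s.\ determined by $h$.
\item Let $F$ be conformal near the closure of a bounded open set $U$. There is a coupling of $(h,\Gamma)$ with a copy $(\widetilde h,\widetilde\Gamma)$ such that, on $U$, the field $\psi:=\widetilde h\circ F-h$ is a continuous function and the pullback of $\widetilde\Gamma$ under $F$ is $e^{\gamma\psi}\Gamma$.
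\end{enumerate}
\end{thm}

In other words, the medium of $h\circ F$ is the pullback of the medium of $h$. Unlike for the LQG measure and metric, there is no correction by a multiple of $\log|F'|$.

\begin{remark}
We use the rotation invariance of the regularization and its exact self-duality. The lattice model of \cite{BDG} has neither property, and we do not prove convergence for it. We also do not treat the time parameter for $\gamma\ge2$.
\end{remark}

\subsection{Outline}

Section~\ref{sec-prelim} collects facts about extremal length and the field.

Section~\ref{sec-tight} proves tightness. We follow the work on the LQG metric \cite{DF,DDDF} in using conformal maps for a Russo--Seymour--Welsh (RSW) estimate, and percolation to pass from quantiles to moments. The new step is a contraction. If the fine scales could conduct very well, insulating circuits of the fine field would let us discard all but a polynomially small fraction of the energy of a test function. This gain beats the subpolynomial cost of the coarse field for every $\gamma$.

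Section~\ref{sec-reg} proves regularity of harmonic functions and compares two regularizations up to a deterministic constant, by a covering argument in the spirit of \cite{GM2}. Section~\ref{sec-limit} constructs subsequential limits.

Section~\ref{sec-unique} shows that the best comparison constant between two limits is $1$. This overall strategy is due to Gwynne and Miller \cite{GM3} for the LQG metric; see \cite{DMMY} for a scaling limit of resistances in critical percolation. Our way of excluding a larger constant is different. By compactness, the constant would be attained by a harmonic function. Duality then produces a function attaining the opposite extreme. A zero-one law makes the functions of the second kind uniformly dense, and they are all orthogonal to the first function, which is impossible.

Section~\ref{sec-proofs} deduces the theorems.

\section{Preliminaries}\label{sec-prelim}

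\subsection{Basic notation}

We write $B_r(z)$ for the open disk and $\A_{a,b}(z):=B_b(z)\setminus\overline{B_a(z)}$, and we omit $z$ when it is $0$. A \emph{circuit} in an annulus is a Jordan curve in it which surrounds the inner disk. The capacity of $\A_{a,b}(z)$ is that of $(\overline{B_a(z)},B_b(z))$. We let $\en_\sigma(u;V):=\int_V\sigma|\nabla u|^2$.

Constants $c,C>0$ may depend on $\gamma$, $\kappa$ and fixed sets, but never on $\ep$. Events defined by quantifying over functions are projections of Borel sets, so they are measurable for the completed $\sigma$-algebra.

\subsection{Extremal length and duality}

For a smooth $\sigma>0$ and a family $\mathcal P$ of rectifiable curves, let
\[
\ell_\sigma(\mathcal P):=\sup_{\rho\ge0}\frac{\inf_{P\in\mathcal P}\int_P\rho\,|dz|}{(\int\sigma\rho^2)^{1/2}},\qquad \Mod_\sigma(\mathcal P):=\ell_\sigma(\mathcal P)^{-2}.
\]
The following facts are classical \cite[Chapter 4]{Ahl}; the weight does not change their proofs. The modulus is increasing in $\sigma$, subadditive in $\mathcal P$, and satisfies $\Mod_\sigma(F\mathcal P)=\Mod_{\sigma\circ F}(\mathcal P)$ for conformal $F$. The capacity of a condenser is the modulus of the curves from $A$ to $\partial O$. If the union of any curves $P_i\in\mathcal P_i$ contains a curve of $\mathcal P$, then $\ell_\sigma(\mathcal P)\le\sum_i\ell_\sigma(\mathcal P_i)$.

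A $\sigma$-harmonic function $u$ on a disk has a \emph{conjugate} $v$, defined by $\nabla v=\sigma(-\partial_2u,\partial_1u)$. It is $1/\sigma$-harmonic and has the same energy density as $u$. This gives the duality of Keller \cite{Kel}. For the two crossing families $\mathcal P,\mathcal P^*$ of a quadrilateral, and for an annulus $\A$,
\begin{equation}\label{eq-dual}
\Mod_\sigma(\mathcal P)\Mod_{1/\sigma}(\mathcal P^*)=1,\qquad \ell_\sigma(\text{circuits in }\A)^2=\cp_{1/\sigma}(\A).
\end{equation}
Taking $\rho=|\nabla g|$ and approximating, we see that if a continuous $g\in H^1$ has oscillation at least $t$ on every circuit in $\A$, then
\begin{equation}\label{eq-circ}
t^2\le\cp_{1/\sigma}(\A)\,\en_\sigma(g;\A).
\end{equation}
We also use the inequalities of Caccioppoli and Moser \cite{Moser}. If $u$ is harmonic and $g>0$ is superharmonic on $\{\chi\ne0\}$, then testing with $\chi^2(u-t)$ and with $\chi^2/g$ gives
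\begin{equation}\label{eq-cacc}
\int\chi^2\sigma|\nabla u|^2\le4\int(u-t)^2\sigma|\nabla\chi|^2,\qquad \int\chi^2\sigma|\nabla\log g|^2\le4\int\sigma|\nabla\chi|^2 .
\end{equation}

\subsection{The field}

For $0<a<b$ the field $\phi_{a,b}$ is smooth and has variance $\log(b/a)$. Its covariance is non-negative and vanishes at distances at least $b$. Its law is invariant under isometries and under change of sign, and $\phi_{ra,rb}(r\,\cdot)$ has the law of $\phi_{a,b}$. Fields with disjoint ranges of scales are independent.

We use the following standard consequences of the Dudley and Borell inequalities, for $r\le1/2$. The variable $\sup_{B_R}|\phi_r|$ has mean $O(\log r^{-1})$ and Gaussian tails with variance $\log r^{-1}$. The variable $r\sup_{B_R}|\nabla\phi_r|$ has mean $O(\sqrt{\log r^{-1}})$ and Gaussian tails with bounded variance. With $B_{Cr}(z)$ in place of $B_R$, its mean is $O(1)$.

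The next coupling is a version of one in \cite{DDDF}.

\begin{lem}\label{lem-conf}
Let $F$ be conformal near the closure of a bounded open set $U$. There is a white noise $\widetilde W$, built from $W$ and an independent noise, with the following property. Let $S\subset U$ be compact and suppose $\lambda_-\le|F'|\le\lambda_+$ near $S$. Then for small $\ep$,
\[
\widetilde\phi_\ep\circ F=\phi_{\ep/\lambda_-}+\zeta_\ep+\psi_\ep\quad\text{on }S.
\]
Here $\zeta_\ep$ is a centered Gaussian field with variance at most $\log(\lambda_+/\lambda_-)$, determined by $W$ at scales $s<\ep/\lambda_-$. The function $\psi_\ep$ converges uniformly, in probability, to $\psi=\widetilde h\circ F-h$.
\end{lem}
\begin{proof}
On $F(U)\times(0,\infty)$ define $\widetilde W$ by
\[
\int g\,d\widetilde W=\int g(F(w),|F'(w)|s)\,|F'(w)|^{3/2}\,W(dw,ds),
\]
and use an independent noise elsewhere. Since $\kappa$ is radial, for small fixed $b$ and $z\in S$,
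\[
\widetilde\phi_{\ep,b}(F(z))=\int s^{-3/2}\kappa\Big(\frac{F(z)-F(w)}{sF'(w)}\Big)\mathbf 1_{\{\ep<s|F'(w)|<b\}}\,W(dw,ds).
\]
If we replace the kernel by $\kappa((z-w)/s)$, we obtain $\phi_{\ep/\lambda_-}+\zeta_\ep$ up to a smooth field which does not depend on $\ep$. Here $\zeta_\ep$ is the contribution of $\ep/|F'(w)|<s<\ep/\lambda_-$.

The two kernels vanish unless $|z-w|\le Cs$. Their difference is $O(s)$ and has $z$-gradient $O(1)$. So the part $\Delta_j$ of the error which comes from $s\in[2^{-j-1},2^{-j}]$ has variance $O(4^{-j})$ and satisfies $\E|\Delta_j(z)-\Delta_j(z')|^2\le C2^{-j}|z-z'|$. Dudley's inequality gives $\E\sup_S|\Delta_j|\le C2^{-j/2}$, uniformly in $\ep$. Summing over $j$ proves the convergence.
\end{proof}

\section{Tightness of the resistance}\label{sec-tight}

\begin{prop}\label{prop-tight}
For every condenser and every $p\in\mathbb R$, we have $\sup_{\ep\in(0,1]}\E[\cp_\ep(A,O)^p]<\infty$.
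\end{prop}

Let $\mathsf C_\ep:=\cp_\ep(\A_{1,2})$ and $\A^\circ:=\A_{1.05,1.95}$, so that $\mathsf C_\ep\le\cp_\ep(\A^\circ)$.

\subsection{An RSW estimate and a tail bound}

\begin{lem}\label{lem-rsw}
There are $c,C>0$ such that $\P[\cp_\ep(\A^\circ)\le C]\ge c$ for all $\ep\in(0,1]$.
\end{lem}
\begin{proof}
We may assume that $\ep$ is small. Let $\mathcal P$ be the family of long crossings of $[-1.3,1.3]\times[-0.1,0.1]$. Four copies of this rectangle fit in $\A^\circ$ in such a way that long crossings of all four contain a circuit. By Pitt's FKG inequality \cite{Pitt}, the gluing inequality for $\ell$, \eqref{eq-dual} and sign symmetry, it is enough to show that $\P[\Mod_{\sigma_\ep}(\mathcal P)\ge c]\ge c$.

Divide the unit circle into four equal arcs centered at $\pm1,\pm i$. For $a$ in the left arc and $b$ in the right arc, let $F_{a,b}$ map $B_1$ conformally onto the ellipse with semi-axes $1.5$ and $0.1$, taking $a,b$ to the two tips and depending continuously on $(a,b)$. These maps extend conformally past the circle, with $\lambda_-\le|F_{a,b}'|\le\lambda_+$ for fixed $\lambda_\pm$. Cut each of the two arcs into $N$ equal pieces. Take $N$ so large that, for any two pieces $I,J$ with midpoints $a,b$, the map $F_{a,b}$ sends $I$ and $J$ to within distance $0.1$ of the tips.

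Consider the conductivity $\sigma_{\ep/\lambda_-}$. By \eqref{eq-dual} and symmetry, the curves in $B_1$ from the left arc to the right arc have modulus at least $1$ with probability at least $1/2$. By subadditivity there are pieces $I,J$ such that the family $\mathcal P_{I,J}$ of curves joining them in $B_1$ has modulus at least $N^{-2}$ with probability at least $1/(2N^2)$.

Apply Lemma~\ref{lem-conf} to the corresponding map $F$. By \eqref{eq-dual}, $1/\Mod(\mathcal P_{I,J})$ is a modulus for the reciprocal conductivity. Keeping the same test metric, we see that adding $\zeta_\ep$ to the field multiplies it by at most a constant in conditional expectation. The variables $\sup|\psi_\ep|$ are tight. Hence $F(\mathcal P_{I,J})$ has $\widetilde\sigma_\ep$-modulus at least $c$ with probability at least $1/(8N^2)$. Each of its curves contains a curve of $\mathcal P$.
\end{proof}

\begin{lem}\label{lem-tail}
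There is a $\delta>0$ such that if $\P[\mathsf C_{\ep'}>q]\le\delta$ for all $\ep'\in[\ep,1]$, then $\E[\mathsf C_\ep^p]\le C_pq^p$ for every $p>0$.
\end{lem}
\begin{proof}
Let $s=2^{-j}\le1/16$. Call $z\in s\Z^2$ open if $\A_{s,2s}(z)$ has capacity at most $q$ for the conductivity $e^{\gamma\phi_{\ep,s}}$. By scaling, each site is open with probability at least $1-\delta$, and the range of dependence is $5s$. For small $\delta$, a Peierls argument shows that with probability at least $1-Ce^{-c/s}$ there is a nearest-neighbor circuit of open sites in $\A_{1.25,1.75}$.

On this event, take the maximum of the potentials of the annuli along the circuit, and set it equal to $1$ inside the circuit. This is a cutoff for $\A_{1,2}$, so
\[
\mathsf C_\ep\le Cs^{-2}q\exp\big(\gamma\sup\nolimits_{B_2}\phi_{s\vee\ep}\big).
\]
The exponential has $2p$th moment at most $e^{C_pj}$. Sum over the first $j$ for which there is a circuit, and use the Cauchy--Schwarz inequality.
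\end{proof}

\subsection{Proof of Proposition~\ref{prop-tight}}

Let $\Lambda(\ep):=\sup_{\ep'\in[\ep,1]}\E[\mathsf C_{\ep'}]$, which is finite. We will show that there is a $c>0$ such that for each small $r$ and each $\ep\in(0,1]$,
\begin{equation}\label{eq-contract}
\P\big[\mathsf C_\ep>r^{c}\Lambda(\ep)+C_r\big]\le\delta ,
\end{equation}
where $C_r$ does not depend on $\ep$. This is clear for $\ep\ge r$, so let $\ep<r$. Write $k=\log r^{-1}$ and $\tau=e^{\gamma\phi_{\ep,r}}$, so that $\sigma_\ep=\sigma_r\tau$ with independent factors.

\medskip\noindent\textit{Step 1: The coarse field.}
The function $\log\cp_r(\A^\circ)$ is $\gamma$-Lipschitz in $\phi_r$ for the supremum norm. By Gaussian concentration and Lemma~\ref{lem-rsw}, with probability at least $1-\delta/2$,
\begin{equation}\label{eq-coarse}
\cp_r(\A^\circ)\le e^{C\sqrt k},\qquad r\sup_{B_3}|\nabla\phi_r|\le C\sqrt k,\qquad \sup_{B_3}|\phi_r|\le Ck .
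\end{equation}
Condition on $\phi_r$ and assume \eqref{eq-coarse}. Let $u$ be the $\sigma_r$-potential of $\A^\circ$.

\medskip\noindent\textit{Step 2: A test function for $\sigma_\ep$.}
For $z\in r\Z^2$, let $\chi_z$ be the $\tau$-potential of $\A_{r,2r}(z)$ and let $u_z$ be the average of $u$ over $B_r(z)$. We have $1\le\sum_z\chi_z\le C$, and
\[
\widetilde u:=\sum_zu_z\chi_z\Big/\sum_z\chi_z
\]
is a cutoff for $\A_{1,2}$ with values in $[0,1]$. If $|z'-z|\le3r$, then $|u_{z'}-u_z|^2\le C\int_{B_{4r}(z)}|\nabla u|^2$ by the Poincar\'e inequality. Together with \eqref{eq-coarse}, this gives
\begin{equation}\label{eq-local}
\en_{\sigma_\ep}(\widetilde u;B_r(z))\le e^{C\sqrt k}\,\en_{\sigma_r}(u;B_{4r}(z))\,S_z,\qquad S_z:=\sum_{|z'-z|\le3r}\en_\tau(\chi_{z'};\C).
\end{equation}
The variable $S_z$ depends only on $\tau$ in $B_{5r}(z)$, and $\E[S_z]\le C\Lambda(\ep)$ by scaling.

\medskip\noindent\textit{Step 3: Insulating circuits.}
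Call $z$ \emph{shielded} if $\cp_\tau(\A_{t,2t}(z))\le T$ for some $t=10^jr$ with $j\ge1$ and $t\le1/100$. We have $\phi_{\ep,r}=\phi_{\ep,t}-\phi_{r,t}$. So by Lemma~\ref{lem-rsw} and scaling, we can choose $T=T(r)$ such that each $t$ succeeds with probability at least $c_0$, where $c_0>0$ does not depend on $r$ or $\ep$.

The field $\tau$ has range $r$, so these events are independent of each other and of $S_z$. Therefore
\begin{equation}\label{eq-shield}
\E\big[S_z\mathbf 1_{\{z\text{ is not shielded}\}}\big]\le Cr^{c_1}\Lambda(\ep)
\end{equation}
for some $c_1>0$.

For each shielded $z\in B_{2.5}$, let $\eta_z$ be the $\tau$-potential of one successful annulus. Set
\[
\widehat u:=\Big(\widetilde u\vee\max_{|z|<1.5}\eta_z\Big)\wedge\min_{|z|\ge1.5}(1-\eta_z).
\]
This is again a cutoff for $\A_{1,2}$. Its gradient is a.e.\ equal to that of $\widetilde u$ or of some $\pm\eta_z$, or to zero. On $B_r(z)$, for shielded $z$, it does not involve $\widetilde u$. So by \eqref{eq-coarse} and \eqref{eq-local},
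\[
\mathsf C_\ep\le e^{C\sqrt k}\sum_{z\text{ not shielded}}\en_{\sigma_r}(u;B_{4r}(z))\,S_z+Cr^{-2}Te^{Ck}.
\]
By \eqref{eq-coarse} and \eqref{eq-shield}, the first term has conditional expectation at most $Ce^{C\sqrt k}r^{c_1}\Lambda(\ep)$. Markov's inequality gives \eqref{eq-contract} with $c=c_1/2$.

\medskip\noindent\textit{Step 4: Conclusion.}
By \eqref{eq-contract} and Lemma~\ref{lem-tail}, $\Lambda(\ep)\le C(r^c\Lambda(\ep)+C_r)$, where $C$ does not depend on $r$. Choosing $r$ with $Cr^c\le1/2$ shows that $\Lambda$ is bounded. Lemma~\ref{lem-tail} then bounds all positive moments of $\mathsf C_\ep$.

For a general condenser, cover $A$ by finitely many disks $B_s(z)$ with $B_{2s}(z)\subset O$, and take the maximum of the potentials of the annuli $\A_{s,2s}(z)$. This bounds the positive moments.

For the negative moments, choose two points in one component of $A$. Choose a distant point $z$ at different distances $a<b$ from them. Every circuit in $\A_{a,b}(z)$ meets both $A$ and $\C\setminus O$. So \eqref{eq-circ} gives $1/\cp_\ep(A,O)\le\cp_{1/\sigma_\ep}(\A_{a,b}(z))$, and $1/\sigma_\ep$ has the law of $\sigma_\ep$. \qed

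\section{Estimates for harmonic functions}\label{sec-reg}

\subsection{Good scales}

Let $r_j:=100^{-j}$.

\begin{lem}\label{lem-scales}
There are $p,M_1>0$ with the following property. Let $E(z,r)$ be events of probability at least $1-p$, with $E(z,r)$ determined by $W$ on $\A_{r/4,11r}(z)\times(0,r]$. Then with probability at least $1-C_Rr_k$, for every $z\in r_{2k}\Z^2\cap B_R$, at least $0.99k$ of the integers $j\in(k,2k]$ satisfy
\begin{equation}\label{eq-good}
E(z,r_j)\text{ occurs}\quad\text{and}\quad r_j\sup_{B_{11r_j}(z)}|\gamma\nabla\phi_{r_j}|\le M_1 .
\end{equation}
\end{lem}
\begin{proof}
Fix $z$. The events $E(z,r_j)$ are independent, so for small $p$ the probability that more than $k/200$ of them fail is at most $2^kp^{k/200}\le100^{-5k}$.

The variables $\xi_i:=r_i\sup_{B_{11r_i}(z)}|\nabla\phi_{r_i,r_{i-1}}|$ are i.i.d.\ with Gaussian tails, and
\[
\sum_{j\le2k}r_j\sup_{B_{11r_j}(z)}|\nabla\phi_{r_j}|\le\sum_{j\le 2k}\sum_{i\le j}100^{i-j}\xi_i\le2\sum_{i\le2k}\xi_i .
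\]
The right side is at most $Ck$ except with probability $100^{-5k}$. In that case the gradient bound fails for at most $k/200$ values of $j$, if $M_1$ is large. There are $O(100^{4k})$ points $z$.
\end{proof}

Say that $(z,r)$ is \emph{$M$-regular} for a conductivity $\sigma$ if
\[
\cp_{\sigma^{\pm1}}(\A_{ir,(i+1)r}(z))\le M\sigma_r(z)^{\pm1}\qquad\text{for }i=1,\dots,9 .
\]
Say that $\sigma$ is \emph{$(k,R)$-regular} if, for each $z\in r_{2k}\Z^2\cap B_R$, the pair $(z,r_j)$ is $M$-regular for at least $0.99k$ integers $j\in(k,2k]$.

Apply Lemma~\ref{lem-scales} to the event that these annuli have bounded capacities for $e^{\pm\gamma\phi_{\ep,r}}$. By Proposition~\ref{prop-tight} and scaling, we can fix $M$ such that
\begin{equation}\label{eq-regular}
\P[\sigma_\ep\text{ is }(k,R)\text{-regular}]\ge1-C_Rr_k\qquad\text{whenever }\ep\le r_{2k}.
\end{equation}
Multiplying $\sigma$ by a function bounded above and below changes only the value of $M$.

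\subsection{Decay of oscillation and energy}

\begin{lem}\label{lem-decay}
Let $(z,r)$ be $M$-regular for $\sigma$, and write $B^i=B_{ir}(z)$ and $\mathfrak c=\sigma_r(z)$. Let $u$ be harmonic in $B^{10}$, or let $u$ be the potential of a condenser with $r$ small enough depending on the condenser. There is a $c=c(M)>0$ such that the following hold for $1\le i\le8$.
\begin{enumerate}
\item[(a)] $\mathfrak c\,(\osc_{B^i}u)^2\le M\en_\sigma(u;B^{i+1}\setminus B^i)$ and $\en_\sigma(u;B^i)\le4M\mathfrak c\,(\osc_{B^{i+1}}u)^2$.
\item[(b)] If $w\ge0$ is continuous and subharmonic in $B^{i+2}$, and has a zero on every circuit in $\A_{ir,(i+1)r}(z)$, then $\sup_{B^i}w\le(1-c)\sup_{B^{i+2}}w$.
\item[(c)] $\osc_{B^2}u\le(1-c)\osc_{B^{10}}u$ and $\en_\sigma(u;B^2)\le(1-c)\en_\sigma(u;B^4)$.
\end{enumerate}
\end{lem}
\begin{proof}
For a potential, take $r$ so small that $B^{10}$ meets at most one of $A$ and $\C\setminus O$, and that their components have diameter greater than $20r$. Then in both cases $u$ attains its extremes over any Jordan subdomain of $B^{10}$ on the boundary. The first part of (a) follows from \eqref{eq-circ}.

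The second part is \eqref{eq-cacc}, with $\chi$ the potential of the $i$th annulus. If $B^{i+1}$ meets $A$ or $\C\setminus O$, we take $t$ to be the value of $u$ there, so that the test function is allowed.

For (b), normalize $\sup_{B^{i+2}}w=1$ and suppose $\sup_{B^i}w\ge1-\eta$ with $\eta\in(0,1/2)$. By \eqref{eq-cacc}, the function $\log(1-w+\eta)$ has energy at most $4M\mathfrak c$ in $B^{i+1}$. By the maximum principle, its oscillation on each circuit in the $i$th annulus is at least $\log(1/2\eta)$. So \eqref{eq-circ} gives $\log(1/2\eta)\le2M$.

For (c), if $u$ is harmonic in $B^4$, apply (b) with $i=2$ to $(u-u(z))_\pm$ and add. If $B^4$ meets $A$, apply (b) with $i=5$ to $1-u$. If it meets $\C\setminus O$, apply it to $u$. Finally, (a) gives $\en_\sigma(u;B^2)\le4M^2\en_\sigma(u;B^4\setminus B^3)$, which implies the energy bound.
\end{proof}

\begin{lem}\label{lem-equi}
Let $a_n$ be conductivities. Suppose that for each $R$ there is an $M$ such that, for each large $k$, $a_n$ is $(k,R)$-regular for all large $n$. Then the following sequences are equicontinuous.
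\begin{enumerate}
\item The potentials of a fixed condenser.
\item Uniformly bounded harmonic functions in an open set, on compact subsets.
\item The harmonic extensions to a Jordan domain $V$ of bounded equicontinuous boundary data.
\end{enumerate}
\end{lem}
\begin{proof}
The first two claims follow by iterating Lemma~\ref{lem-decay}(c). For the third, let $x\in\partial V$ and let $t$ be the supremum of the boundary data on a small disk around $x$. The function $(u-t)_+$, extended by zero off $V$, is subharmonic in that disk. It has a zero on every small circuit around $x$. Iterating Lemma~\ref{lem-decay}(b), and doing the same for $-u$, gives equicontinuity at $\partial V$.
\end{proof}

\subsection{Compactness and comparison of two regularizations}

\begin{prop}\label{prop-compact}
For each condenser, every sequence $\ep\to0$ has a subsequence along which $\log\cp_\ep(A,O)$ converges in $L^2$.
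\end{prop}
\begin{proof}
Let $\mu_\ep$ be the energy measure of the potential, normalized to have mass $1$. By \eqref{eq-regular} and Lemma~\ref{lem-decay}(c), there is a $\beta>0$ with $\E[\sup_x\mu_\ep(B_s(x))]\le Cs^\beta$ for $s\ge\ep$.

The derivative of $\log\cp_\ep$ with respect to $\phi_\ep$ is $\gamma\mu_\ep$. For $r>\ep$, the covariance of $\phi_{\ep,r}$ at $(x,y)$ is at most $\int_\ep^r\mathbf 1_{\{|x-y|<s\}}\,ds/s$. So the Gaussian Poincar\'e inequality gives
\[
\E\big[\operatorname{Var}(\log\cp_\ep\mid\phi_r)\big]\le\gamma^2\int_\ep^r\E\big[\sup_x\mu_\ep(B_s(x))\big]\frac{ds}s\le Cr^\beta .
\]
For fixed $r$, the variables $\E[\log\cp_\ep\mid\phi_r]$ are bounded in $L^2$ and are $\gamma$-Lipschitz functions of $\phi_r\in C(\overline O)$. They are therefore precompact in $L^2$, by the Arzel\`a--Ascoli theorem and dominated convergence. A diagonal argument over $r\to0$ finishes the proof.
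\end{proof}

\begin{prop}\label{prop-bilip}
There is a deterministic $K_0$ such that for every condenser,
\[
\P[\cp_{\ep'}(A,O)\le K_0\cp_\ep(A,O)]\to1\quad\text{as }\ep,\ep'\to0.
\]
\end{prop}
\begin{proof}
Fix $R$ with $\overline O\subset B_{R-1}$. By \eqref{eq-regular}, it suffices to prove the inequality when $k$ is large and both $\sigma_\ep$ and $\sigma_{\ep'}$ are $(k,R)$-regular. Let $u$ be the $\sigma_\ep$-potential. Let $\nu$ be its energy measure plus the uniform measure on $B_R$ of the same total mass.

Let $x\in\overline O$, and let $z$ be a nearest point of $r_{2k}\Z^2$. We have $\nu(B_{r_k}(x))\le100^{6k}\nu(B_{r_{2k}}(x))$. So all but $0.3k$ of the $j\in(k,2k]$ satisfy
\begin{equation}\label{eq-double}
\nu(B_{100r_j}(x))\le100^{20}\,\nu(B_{r_j}(x)).
\end{equation}
Choose such a $j>1.1k$ for which $(z,r_j)$ is regular for both conductivities. There are at least $0.08k$ coarser regular scales, so $\osc_{B_{5r_j}(z)}u\le1/2$ by Lemma~\ref{lem-decay}(c).

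By Vitali's lemma there are finitely many of these triples $(x_i,z_i,s_i)$, where $s_i$ is the chosen radius, such that the disks $B_{s_i}(x_i)$ are disjoint and the disks $B_{4s_i}(z_i)$ cover $\overline O$. Let $\chi_i$ be the $\sigma_{\ep'}$-potential of $\A_{4s_i,5s_i}(z_i)$, and set
\[
\omega_i:=\osc_{B_{5s_i}(z_i)}u,\qquad \rho:=\max_i\omega_i|\nabla\chi_i| .
\]

Consider a curve in $\overline O$ from $A$ to $\partial O$. Choose a disk $B_{4s_i}(z_i)$ containing its starting point, follow the curve until it leaves $B_{5s_i}(z_i)$, and repeat. Each completed piece has $\rho$-length at least $\omega_i$, which bounds the change of $u$ along it. The last piece changes $u$ by at most $1/2$. So the curve has $\rho$-length at least $1/2$.

By regularity, Lemma~\ref{lem-decay}(a) and \eqref{eq-double},
\begin{align*}
\cp_{\ep'}(A,O)&\le4\sum_i\omega_i^2M\sigma_{s_i}(z_i)\le4M^2\sum_i\nu(B_{7s_i}(x_i))\\
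&\le8M^2100^{20}\cp_\ep(A,O).\qedhere
\end{align*}
\end{proof}

\section{Subsequential limits}\label{sec-limit}

\subsection{Convergence of media}

This subsection is deterministic. In any medium,
\begin{equation}\label{eq-level}
\Gamma(u)(\{u=t\})=0\qquad\text{for every }t.
\end{equation}
To see this, apply properties 2 and 3 of Definition~\ref{def-medium} to $F_n(u)$, where $F_n$ converges uniformly to the identity, $F_n(0)=0$, $0\le F_n'\le1$ and $F_n'(t)=0$. In particular, $\Gamma(u)$ restricted to an open set depends only on $u$ there. Functions defined only on an open set will be handled by multiplying them by cutoffs.

\begin{lem}\label{lem-slice}
Let $\Gamma,\Gamma'$ be media and let $V$ be open. Suppose $\cp'(A,O)\le K\cp(A,O)$ for all dyadic condensers with $O\subset V$. Then each $u\in\D$ with support in $V$ belongs to $\D'$, and $\Gamma'(u)\le K\Gamma(u)$.
\end{lem}
\begin{proof}
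Fix small $t,\theta>0$. For $j\ge0$ let $F_j$ be a smooth function which increases from $0$ to $1$ on $[(j+\theta)t,(j+1-\theta)t]$, is constant on either side, and has $F_j'\le1/((1-3\theta)t)$. Whenever $\{u\ge(j+1)t\}$ is non-empty, choose a dyadic condenser with
\[
\{u\ge(j+1)t\}\subset A_j\subset\{F_j(u)=1\},\qquad \{F_j(u)>0\}\subset O_j\subset\{u>jt\}.
\]
Do the same for $-u$. Since $F_j(\pm u)$ are cutoffs, the sum of $t^2\cp(A_j,O_j)$ over both families is at most $(1-3\theta)^{-2}\en(u)$.

Take almost optimal $[0,1]$-valued cutoffs for these condensers in $\Gamma'$. By \eqref{eq-level}, their energy measures are mutually singular. Their signed sum, multiplied by $t$, is uniformly within $t$ of $u$. Letting $t,\theta\to0$ gives $u\in\D'$ and $\en'(u)\le K\en(u)$.

To localize, we use the identity
\[
\en(\varphi\cos\lambda u)+\en(\varphi\sin\lambda u)=\en(\varphi)+\lambda^2\int\varphi^2\,d\Gamma(u),
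\]
as in the domination principle of \cite{Mos}. Letting $\lambda\to\infty$ gives $\int\varphi^2d\Gamma'(u)\le K\int\varphi^2d\Gamma(u)$ for a dense set of $\varphi$ supported in $V$.
\end{proof}

Call a tame sequence $u_n$ \emph{stiff in $V$} if $\Gamma_n(u_n,d_n)\to0$ vaguely in $V$ for every tame sequence $d_n\to0$.

\begin{lem}\label{lem-gamma}
Let $\Gamma_n$ be media. Suppose that each dyadic condenser has equicontinuous potentials in $\Gamma_n$, and that its capacities converge to a limit in $(0,\infty)$. Then $\Gamma_n$ converges to a medium $\Gamma$ whose capacities are these limits. Moreover, if $f_n\to f$ locally uniformly, with $f_n$ continuous, then the following hold.
\begin{enumerate}
\item[(a)] The recovery sequences are the tame sequences which are stiff in $\C$. If $u_n\to u$ is stiff in $V$ and $w_n\to w$ is tame, then $\Gamma_n(u_n,w_n)\to\Gamma(u,w)$ vaguely in $V$.
\item[(b)] $e^{f_n}\Gamma_n\to e^f\Gamma$.
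\item[(c)] A tame sequence which is $e^{f_n}\Gamma_n$-harmonic in $V$ is stiff in $V$, and its limit is $e^f\Gamma$-harmonic in $V$.
\end{enumerate}
\end{lem}
\begin{proof}
The space $C_0(\C)$ is separable. So along a subsequence the energies, extended by $+\infty$, converge variationally to a lower semicontinuous functional $\en$ \cite[Theorem 8.5]{DM}. We may assume that all the potentials converge too. Let $\D$ be the set of $u\in C_c$ with $\en(u)<\infty$. It contains the limits of the potentials, so $\D\cap C_c(V)$ is uniformly dense in $C_c(V)$ for every open $V$.

By composing with functions which are flat near $0$, we can choose a recovery sequence for $u$ supported in the support of $u$. In the same way a cutoff has a recovery sequence of cutoffs. Hence capacities converge to those of $\en$.

Let $u_n\to u$ be a recovery sequence and let $d_n\to0$ be tame. Comparing with $u_n+td_n$ for small $t$ shows that $\en_n(u_n,d_n)\to0$. For tame $\varphi_n$, the Leibniz rule gives
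\begin{equation}\label{eq-leib}
\int\varphi_n\,d\Gamma_n(u_n,d_n)=\en_n(u_n,\varphi_nd_n)-\int d_n\,d\Gamma_n(u_n,\varphi_n)\to0 .
\end{equation}
The measures $\Gamma_n(u_n,d_n)$ have bounded total variation, so $u_n$ is stiff. Conversely, if $u_n$ is stiff and $w_n$ is tame with the same limit, then
\begin{equation}\label{eq-pyth}
\Gamma_n(w_n)-\Gamma_n(u_n)-\Gamma_n(w_n-u_n)\to0\quad\text{weakly},
\end{equation}
so $u_n$ is a recovery sequence.

By the chain rule, $C^1$ functions of stiff sequences are stiff. Thus $\D$ is stable under such functions and $\en$ is a quadratic form on it. The identity
\[
2\int\varphi_n\,d\Gamma_n(u_n)=2\en_n(u_n,\varphi_nu_n)-\en_n(\varphi_n,u_n^2),
\]
applied to recovery sequences, shows that $\Gamma_n(u_n)$ has a weak limit $\Gamma(u)$. Bilinearity and the chain rule pass to the limit, so $\Gamma$ is a medium. By Lemma~\ref{lem-slice} it is determined by its capacities, so the whole sequence converges.

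If $u_n\to u$ is stiff in $V$ and $\bar u_n$ is a recovery sequence for $u$, then $\Gamma_n(u_n-\bar u_n)\to0$ vaguely in $V$. This gives (a). Part (b) follows from \eqref{eq-pyth}. For (c), apply \eqref{eq-leib} to $e^{f_n}\Gamma_n$ with $\varphi_n$ supported in $V$, and then use (a).
\end{proof}

\subsection{Limits of $\sigma_\ep$}

Call a deterministic sequence $\ep_n\to0$ \emph{convergent} if the capacities of all dyadic condensers and all annuli with rational center and radii converge a.s., both for $\sigma_{\ep_n}$ and for $1/\sigma_{\ep_n}$. By Proposition~\ref{prop-compact}, every sequence has a convergent subsequence. The limiting capacities lie in $(0,\infty)$ and satisfy \eqref{eq-regular}.

By the Borel--Cantelli lemma, a.s.\ the limiting capacities are $(k,R)$-regular for all large $k$. So the hypothesis of Lemma~\ref{lem-equi} holds, with $2M$ in place of $M$. Lemma~\ref{lem-gamma} now gives media $\Gamma$ and $\Gamma^*$ such that a.s.
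\[
\sigma_{\ep_n}\to\Gamma,\qquad 1/\sigma_{\ep_n}\to\Gamma^* .
\]
Capacities are positive, so $\en(w)>0$ for $w\ne0$ and energy minimizers are unique. By Lemma~\ref{lem-equi}, for every condenser the potentials converge uniformly and the capacities converge. The same holds after multiplication by $e^f$, for any continuous $f$.

The next properties are inherited from $\sigma_{\ep_n}$ through Lemma~\ref{lem-gamma}(b).
\begin{itemize}
\item \emph{Symmetry.} The law of $\Gamma$ is invariant under isometries, and $\Gamma^*$ is the medium associated with $-W$.
\item \emph{Shifts.} Adding to $W$ a function $g\in L^2$ supported in $\{s\ge s_0\}$, for some $s_0>0$, multiplies $\Gamma$ by a positive continuous function which depends only on $g$.
\item \emph{Locality and scaling.} The restriction of $\sigma_r^{-1}\Gamma$ to an open set $V$ is determined by $W$ at scales $s\le r$ within distance $r/2$ of $V$. After dilation by $1/r$, the medium $\sigma_r^{-1}\Gamma$ has the law of the limit along $\ep_n/r$.
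\end{itemize}

\begin{lem}\label{lem-approx}
Almost surely the following holds. Let $f$ be continuous and let $u\in\D$ be $e^f\Gamma$-harmonic near the closure of a disk $V$. Then $u$ has a recovery sequence which is $e^f\sigma_{\ep_n}$-harmonic in $V$.
\end{lem}
\begin{proof}
Take any recovery sequence and replace it in $V$ by its harmonic extension. By Lemma~\ref{lem-equi}, the result is equicontinuous. Any limit point agrees with $u$ off $V$ and has energy at most that of $u$. Since $u$ is harmonic near $\overline V$, the limit point is $u$.
\end{proof}

Consequently the maximum principle and parts (a) and (c) of Lemma~\ref{lem-decay} hold for harmonic functions and potentials of $\Gamma$, with the sets on the right sides replaced by their closures. In particular, a harmonic function with no energy on a connected open set is constant there.

\section{Uniqueness of the limit}\label{sec-unique}

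A \emph{limit pair} $(\Gamma,\Gamma')$ consists of the limits along two convergent sequences, for the same noise. Let $K$ be the smallest constant such that, for every limit pair, a.s.\ $\D\subset\D'$ and $\Gamma'\le K\Gamma$. It is finite by Proposition~\ref{prop-bilip} and Lemma~\ref{lem-slice}. Exchanging the two sequences shows that $\D=\D'$, that $K\ge1$, and that both
\[
Q:=K\Gamma-\Gamma'\qquad\text{and}\qquad\overline Q:=K\Gamma'-\Gamma
\]
are non-negative. The dual pair $(\Gamma^*,\Gamma'^*)$ has the same law as $(\Gamma,\Gamma')$.

\begin{prop}\label{prop-unique}
We have $K=1$.
\end{prop}

For the rest of this section we assume that $K>1$.

\subsection{The optimal constant is not attained}

\begin{lem}\label{lem-rigid}
For every limit pair, a.s.\ the following holds. Let $V$ be open and connected and let $f$ be Lipschitz. If $u$ is $e^f\Gamma$-harmonic in $V$ and $Q(u)(V)=0$, then $u$ is constant in $V$.
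\end{lem}
\begin{proof}
Suppose that with positive probability there is a counterexample. We may take $V$ to be a rational disk, with the assumptions holding near $\overline V$. By the Cauchy--Schwarz inequality for $Q$,
\begin{equation}\label{eq-null}
\Gamma'(u,w)=K\Gamma(u,w)\quad\text{on }V,\qquad\text{for all }w\in\D.
\end{equation}
In particular $u$ is also $e^f\Gamma'$-harmonic.

\medskip\noindent\textit{Step 1: The conjugate attains the opposite extreme.}
Let $u_n$ and $u_n'$ be the harmonic recovery sequences of Lemma~\ref{lem-approx} for the two media. Let $v_n$ and $v_n'$ be their conjugates in $V$, normalized to vanish at the center. They are harmonic for the reciprocal conductivities and have bounded energy. By Lemmas~\ref{lem-decay}(a) and~\ref{lem-equi}, they converge locally uniformly along a subsequence, say to $v$ and $v'$. A function and its conjugate have the same energy density, so Lemma~\ref{lem-gamma} gives
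\begin{equation}\label{eq-conj}
\Gamma^*(v)=e^{2f}\Gamma(u),\qquad \Gamma'^*(v')=e^{2f}\Gamma'(u)=Ke^{2f}\Gamma(u)\qquad\text{on }V.
\end{equation}

We claim that $v'=Kv$. To prove this we express increments of $v$ as fluxes. Let $x\ne y$ be rational points of $V$ which are close together. Let $D_1,D_2\subset V$ be the two closed disks of radius $|x-y|$ whose boundaries pass through $x$ and $y$. For small dyadic $s$, let
\[
w:=1-\prod_{z}(1-\chi_z),
\]
where $z$ runs over the points of $s\Z^2$ within distance $s$ of $D_1$, and $\chi_z$ is the $\Gamma$-potential of $\A_{s,2s}(z)$. Define $\varphi$ in the same way from $D_2$ and $\Gamma^*$. These functions equal $1$ on their disks and vanish at distance at least $3s$ from them. Choose $[0,1]$-valued recovery sequences $w_n$ and $\varphi_n$ with the same two properties. By Lemma~\ref{lem-gamma}(a) and integration by parts,
\begin{equation}\label{eq-flux}
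\int\varphi e^f\,d\Gamma(u,w)=\lim_n\int\varphi_n\,dw_n\wedge dv_n=\lim_n\int v_n\,d\varphi_n\wedge dw_n .
\end{equation}

The form $d\varphi_n\wedge dw_n$ is supported in $B_{Cs}(x)\cup B_{Cs}(y)$. On the boundary of each of these two disks, the map $(\varphi_n,w_n)$ winds once around the boundary of the unit square. So the integrals of the form over the two disks are $1$ and $-1$, and we label $D_1,D_2$ so that the first is at $x$.

By the Cauchy--Schwarz inequality, the total variation of the form has upper limit at most
\[
Z_s:=\sum_{a\in\{x,y\}}\Big(\Gamma(w)(\overline{B_{Cs}(a)})\;\Gamma^*(\varphi)(\overline{B_{Cs}(a)})\Big)^{1/2}.
\]
The first factor is bounded by a constant times a sum of $O(1)$ capacities at scale $s$ near $a$, and the second by a similar sum of dual capacities. Divide the first by $\sigma_s(a)$ and multiply the second by it. Proposition~\ref{prop-tight} then shows that $\E[Z_s]$ is bounded. So a.s.\ $Z_s$ is bounded along some sequence $s\to0$. Since $v$ is continuous, \eqref{eq-flux} converges to $v(x)-v(y)$ along that sequence.

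Repeat the argument for the primed media, with the same $w$ and $\varphi$. This multiplies $Z_s$ by at most $K$, so $\int\varphi e^fd\Gamma'(u,w)\to v'(x)-v'(y)$. By \eqref{eq-null}, $v'(x)-v'(y)=K(v(x)-v(y))$. The claim follows.

Now \eqref{eq-conj} shows that $v$ is not constant and that $K\Gamma'^*(v)=\Gamma^*(v)$ on $V$. The dual pair has the law of $(\Gamma,\Gamma')$. We conclude that for some deterministic disk $V_0$, with positive probability there is a $w\in\D$ which is not constant on $V_0$ and satisfies $\overline Q(w)(V_0)=0$.

\medskip\noindent\textit{Step 2: A zero-one law.}
For a disk $B$, let $\mathcal N(B)$ be the closure in $C(\overline B)$ of
\[
\{w|_{\overline B}:w\in\D,\ \overline Q(w)(B)=0\}.
\]
By the chain rule it is an algebra containing the constants.

A shift of $W$ by $g\in L^2$ supported in $\{s\ge s_0\}$ multiplies $\Gamma$ and $\Gamma'$ by the same positive function, so it does not change $\mathcal N(B)$. These shifts are dense in the Cameron--Martin space. Hence the distance from $\mathcal N(B)$ to any fixed function is a.s.\ constant, and $\mathcal N(B)$ is a.s.\ equal to a deterministic algebra. By invariance of the law, these algebras are carried to one another by isometries.

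By Step 1, $\mathcal N(V_0)$ contains a non-constant function $w_0$. Choose $x_0$ and $t$ such that $B_{10t}(x_0)\subset V_0$ and $w_0$ is not constant on $B_t(x_0)$. Let $B$ be a disk of radius at most $t$. Then $w_0\circ I\in\mathcal N(B)$ for every isometry $I$ with $I(B)\subset V_0$.

Suppose $\mathcal N(B)$ does not separate two points $x\ne y$ of $\overline B$. Then $w_0(x')=w_0(y')$ whenever $x',y'\in B_{5t}(x_0)$ and $|x'-y'|=|x-y|$. Any two points of $B_t(x_0)$ are joined by a chain of such steps, so $w_0$ is constant on $B_t(x_0)$, which is false. By the Stone--Weierstrass theorem, $\mathcal N(B)=C(\overline B)$.

\medskip\noindent\textit{Step 3: Contradiction.}
Let $B\subset V$ be a rational disk of radius at most $t$, and let $w\in\D$ satisfy $\overline Q(w)(B)=0$. Then $\Gamma(u,w)=K\Gamma'(u,w)$ on $B$. Since $K>1$, this and \eqref{eq-null} give $\Gamma(u,w)=0$ on $B$. For $\chi\in\D$ supported in $B$, harmonicity and the Leibniz rule yield
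\[
0=\int e^f\,d\Gamma(u,\chi w)=\int w\,e^f\,d\Gamma(u,\chi).
\]
By Step 2 these $w$ are dense in $C(\overline B)$, so the measure $\Gamma(u,\chi)$ vanishes. Taking $\chi$ to be $u$ times a cutoff shows that $\Gamma(u)(B)=0$. So $u$ is constant on every such $B$, and therefore on $V$.
\end{proof}

\subsection{A uniform gap}

\begin{lem}\label{lem-gap}
For all $p,L>0$ there is a $c>0$ such that, for every limit pair, the following holds with probability at least $1-p$. Let $V=\A_{1,5}$ and let $f$ be $L$-Lipschitz with $f(0)=0$. If $u\in\D$ is $e^f\Gamma$-harmonic in $V$ and $\osc_Vu\le L\osc_{\partial B_3}u$, then
\[
Q(u)(V)\ge c\,(\osc_Vu)^2 .
\]
\end{lem}
\begin{proof}
Suppose not. Then there are limit pairs $(\Gamma_n,\Gamma_n')$ for which the statement with $c=1/n$ fails with probability greater than $p$. By Proposition~\ref{prop-compact} and a diagonal argument, we may assume that their capacities and dual capacities converge a.s.\ to those of a limit pair $(\Gamma,\Gamma')$.

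Almost surely, for each large $k$, the media $\Gamma_n$ and $\Gamma_n'$ are then $(k,R)$-regular with constant $2M$ for all large $n$. They satisfy Lemma~\ref{lem-decay}(c), so their potentials are equicontinuous. Lemma~\ref{lem-gamma} gives $\Gamma_n\to\Gamma$ and $\Gamma_n'\to\Gamma'$.

With probability at least $p$ the failure occurs for infinitely many $n$. On this event we obtain $f_n$ and $e^{f_n}\Gamma_n$-harmonic functions $u_n$ on $V$ with
\[
|u_n|\le1,\qquad \osc_{\partial B_3}u_n\ge1/L,\qquad Q_n(u_n)(V)\to0 .
\]
By Lemma~\ref{lem-decay}, the $u_n$ are locally equicontinuous and have locally bounded energy. Pass to a subsequence along which $f_n\to f$ and $u_n\to u$. Multiply by tame cutoffs equal to $1$ on $V':=\A_{2,4}$.

By Lemma~\ref{lem-gamma}(c), $u_n$ is stiff in $V'$ for $\Gamma_n$, and $u$ is $e^f\Gamma$-harmonic there. The two media have the same tame sequences. For any tame $d_n$, the measure $K\Gamma_n(u_n,d_n)-\Gamma_n'(u_n,d_n)$ has total variation on $V'$ at most
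\[
\big(Q_n(u_n)(V)\,Q_n(d_n)(V)\big)^{1/2}\to0 .
\]
So $u_n$ is also stiff in $V'$ for $\Gamma_n'$. By Lemma~\ref{lem-gamma}(a), $Q_n(u_n)\to Q(u)$ vaguely in $V'$, whence $Q(u)(V')=0$. But $u$ is not constant on $\partial B_3$. This contradicts Lemma~\ref{lem-rigid}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-unique}}

Let $p$ and $M_1$ be as in Lemma~\ref{lem-scales}, let $L:=M_1\vee(2M\cdot100^{10})$, and let $c$ be given by Lemma~\ref{lem-gap}. Fix a limit pair. Let $E(z,r)$ be the event of Lemma~\ref{lem-gap} for the pair $(\sigma_r^{-1}\Gamma,\sigma_r^{-1}\Gamma')$, centered at $z$ and dilated by $1/r$. By locality and scaling, Lemma~\ref{lem-scales} applies to these events. Almost surely its conclusion holds, and $\Gamma$ is $(k,R)$-regular, for every $R$ and all large $k$.

Let $u$ be the $\Gamma$-potential of a dyadic condenser and let $\mu:=\Gamma(u)$. By \eqref{eq-level}, $\mu$ is carried by $O\setminus A$. As for any finite measure in the plane, $\mu$-a.e.\ $x$ satisfies $\mu(B_r(x))\ge r^3$ for all small $r$.

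Fix such an $x\in O\setminus A$ and a large $k$, and let $z$ be a nearest point of $r_{2k}\Z^2$. At most $0.4k$ of the $j\in(k,2k]$ violate \eqref{eq-double} for $\mu$. So there is an $r=r_j$ which satisfies \eqref{eq-double} for $\mu$, satisfies \eqref{eq-good}, and makes $(z,r)$ regular. Write $\mathfrak c=\sigma_r(z)$ and $V=\A_{r,5r}(z)$. By Lemma~\ref{lem-decay}(a) and the maximum principle,
\begin{align*}
M^{-1}\mathfrak c\,(\osc_Vu)^2&\le\mu(B_{100r}(x))\le100^{20}\mu(B_{2r}(z))\\
&\le4M\cdot100^{20}\,\mathfrak c\,(\osc_{\partial B_{3r}(z)}u)^2 .
\end{align*}

Thus $u$ satisfies the hypothesis in the event $E(z,r)$, with $f=\gamma(\phi_r(z+r\,\cdot)-\phi_r(z))$ on the relevant disk. We obtain
\[
Q(u)(B_{100r}(x))\ge c\,e^{-5M_1}\mathfrak c\,(\osc_Vu)^2\ge c'\mu(B_{100r}(x)),
\]
where $c'>0$ depends on neither the limit pair nor the condenser. This holds for arbitrarily small $r$. The Lebesgue--Besicovitch differentiation theorem gives $Q(u)\ge c'\mu$.

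Therefore $\cp'(A,O)\le\en'(u)\le(K-c')\cp(A,O)$ for every dyadic condenser. By Lemma~\ref{lem-slice}, $\Gamma'\le(K-c')\Gamma$ for every limit pair. This contradicts the definition of $K$. \qed

\section{Proofs of the main theorems}\label{sec-proofs}

\subsection{Resistance and the limiting medium}

\begin{proof}[Proof of Theorem~\ref{thm-res} and Theorem~\ref{thm-form}(1)]
By Proposition~\ref{prop-unique}, all convergent sequences have the same limit $\Gamma$. Every sequence has a convergent subsequence. Together with Lemma~\ref{lem-gamma}(b), this gives the convergence in Theorem~\ref{thm-form}(1), and the convergence of capacities in probability. Proposition~\ref{prop-tight} upgrades the latter to $L^p$.

For the exit law, work along a convergent sequence. By density and the maximum principle we may assume that $g\in\D$, and replace it by a recovery sequence. The harmonic extensions to $D$ are equicontinuous by Lemma~\ref{lem-equi}. Any limit point minimizes $\en$ among functions equal to $g$ off $D$. Indeed, such a function is $g+w$ with $w=0$ off $D$, and $w$ has a recovery sequence vanishing off $D$. The minimizer is unique.
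\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-form}(2)]
Let $\mathcal K\subset L^2(\C\times(0,1))$ be the space of shifts of $W$ which leave $h$ unchanged. Take the Fourier transform in the spatial variable. Then $g\in\mathcal K$ exactly when, for a.e.\ frequency $\xi$, the function $\widehat g(\xi,\cdot)$ is orthogonal to $e_\xi(s):=s^{1/2}\widehat\kappa(s\xi)$.

For each $\xi$, project $\widehat g(\xi,\cdot)\mathbf 1_{\{s>s_0\}}$ onto the orthogonal complement of $e_\xi\mathbf 1_{\{s>s_0\}}$. This gives elements of $\mathcal K$ supported in $\{s\ge s_0\}$, which converge to $g$ as $s_0\to0$. Such shifts leave $\sigma_\ep$ unchanged for $\ep<s_0$, and hence leave $\Gamma$ unchanged. So $\Gamma$ is invariant under a dense subset of $\mathcal K$. It is therefore measurable with respect to the component of $W$ orthogonal to $\mathcal K$, which generates the same $\sigma$-algebra as $h$.
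\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-form}(3)]
Use the coupling of Lemma~\ref{lem-conf}, and let $\widehat\Gamma$ be $e^{-\gamma\psi}$ times the pullback of $\widetilde\Gamma$. Fix $\eta>0$. Let $V$ be a disk with closure in $U$, near which $\lambda\le|F'|\le e^\eta\lambda$ for some $\lambda$. For a dyadic condenser in $V$, let $\widehat\cp_\ep$ be its capacity for $\exp(\gamma\phi_{\ep/\lambda}+\gamma\zeta_\ep)$. By part (1) and conformal invariance of the energy, $\widehat\cp_\ep$ converges in probability to the capacity $\widehat\cp$ for $\widehat\Gamma$.

Let $\mathcal F_r$ be generated by the auxiliary noise and by $W$ at scales $s\ge r$. Using the $\sigma_{\ep/\lambda}$-potential as a test function gives
\[
\E[\widehat\cp_\ep\mid\mathcal F_{\ep/\lambda}]\le e^{\gamma^2\eta/2}\cp_{\ep/\lambda}.
\]
By Fatou's lemma and Theorem~\ref{thm-res}, $\E[\widehat\cp\,;H]\le e^{\gamma^2\eta/2}\E[\cp\,;H]$ for every $r>0$ and $H\in\mathcal F_r$. Hence $\widehat\cp\le e^{\gamma^2\eta/2}\cp$ a.s.

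By Lemma~\ref{lem-slice}, $\widehat\Gamma\le e^{\gamma^2\eta/2}\Gamma$ on $V$. Covering $U$ by such disks and letting $\eta\to0$ gives $\widehat\Gamma\le\Gamma$ on $U$. The coupling is symmetric, so the same argument for $F^{-1}$ gives the reverse inequality.
\end{proof}

\subsection{The diffusion}

Let $\gamma<2$. In this subsection $\tau_V$ denotes the exit time of $Y^\ep$ from $V$. If $G_V$ is the Green's function of $-\nabla\cdot\sigma_\ep\nabla$ in $V$, then $E^\ep_x[\tau_V]=\int G_V(x,y)\,m_\ep(dy)$.

\begin{lem}\label{lem-upper}
There is a $\beta>0$ such that for each $R\ge1$ there are tight random variables $\Xi_\ep$ with
\[
\int_{B_r(x)}G_{B_R}(x,y)\,m_\ep(dy)\le\Xi_\ep r^\beta\qquad\text{for all }x\in B_R,\ r\le2R .
\]
The same holds, after a deterministic change of $\Xi_\ep$, if $\sigma_\ep$ and $m_\ep$ are multiplied by $e^f$ with $f$ bounded.
\end{lem}
\begin{proof}
For dyadic $t\le R$, let $Z_t(x)$ be the sum of $\cp_{1/\sigma_\ep}(\A_{t,2t}(z))$ over $z\in t\Z^2\cap B_{30t}(x)$. Let $g=G_{B_R}(x,\cdot)$, extended by zero. For dyadic $s$, let $T$ be the maximum of $g$ outside $B_{10s}(x)$.

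The function $g\wedge T$ has energy $T$ and satisfies the maximum principle away from $x$. Cover $\A_{10t,20t}(x)$ by disks $B_t(z)$ and apply \eqref{eq-circ} around each of them. The oscillation of $g\wedge T$ on this annulus is then at most
\[
C\big(Z_t(x)\,\en_{\sigma_\ep}(g\wedge T;\A_{7t,23t}(x))\big)^{1/2}.
\]
Summing over dyadic $t\ge s$ and using the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq-green}
G_{B_R}(x,y)\le T\le C\sum_{t\ge s}Z_t(x)\qquad\text{for }|y-x|\ge10s .
\end{equation}

By Proposition~\ref{prop-tight}, $\sigma_{t\vee\ep}(x)Z_t(x)$ has bounded moments of all orders. Let $q=2/\gamma$, which lies in $(1,4/\gamma^2)$. Split the field at scale $s\vee\ep$, and use scaling and the $L^q$ bound for $m_\ep$. For $s\le t$ this gives
\[
\E\Big[\Big(\frac{m_\ep(B_{30s}(x))}{\sigma_{t\vee\ep}(x)}\Big)^q\Big]\le Cs^{(2+\gamma^2/2)q-\gamma^2q^2/2}=Cs^{2+(2-\gamma)^2/\gamma}.
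\]
By H\"older's inequality, a slightly lower moment of $m_\ep(B_{30s}(x))Z_t(x)$ is $O(s^{2+c})$. Take a union bound over dyadic $s\le t$ and $x\in s\Z^2\cap B_{2R}$. This gives $\beta>0$ and tight $\Xi_\ep$ such that all these products are at most $\Xi_\ep s^{2\beta}$.

The radius $30$ leaves room to replace a general $x$ by a nearest grid point. So by \eqref{eq-green}, the integral over $10s\le|y-x|\le20s$ is at most $C\Xi_\ep s^{2\beta}\log(2R/s)$. Now sum over $s$.
\end{proof}

\begin{lem}\label{lem-lower}
For all $R,r,\eta>0$ there is a $t>0$ such that, for all small $\ep$, with probability at least $1-\eta$,
\[
\sup_{x\in B_R}P^\ep_x[\tau_{B_r(x)}\le t]\le\eta .
\]
\end{lem}
\begin{proof}
Let $V=\A_{1,5}$. We first claim that for large $L$, the following holds with probability at least $1-p$, uniformly in $\ep$. For all continuous $f$ with $|f|\le11M_1$, the diffusion with conductivity $e^f\sigma_\ep$ and speed measure $e^fm_\ep$ has mean exit time from $V$ at most $L$ from every point, and at least $1/L$ from every point of $\partial B_3$.

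The upper bound follows from Lemma~\ref{lem-upper}. For the lower bound, let $y\in\partial B_3$ and let $g$ be the Green's function in $V$ with pole $y$. The set $\{g\ge T\}$ has capacity $1/T$ in $V$, so
\[
\max_{\partial B_1(y)}g\ge1/\cp(\overline{B_1(y)},V).
\]
Apply \eqref{eq-cacc} and \eqref{eq-circ} to $\log g$ on small disks covering $\partial B_1(y)$. This bounds its oscillation on that circle in terms of finitely many capacities and dual capacities, uniformly in $y$. By Proposition~\ref{prop-tight} and the minimum principle, $g$ is bounded below on $B_1(y)$ with high probability. So is $\inf_ym_\ep(B_1(y))$, since $m$ has full support. This proves the claim.

On the event of the claim, $E_y[\tau_V^2]\le2L^2$ by the Markov property. By the Paley--Zygmund inequality, $P_y[\tau_V\ge1/(2L)]\ge c(L)>0$ for $y\in\partial B_3$.

Apply Lemma~\ref{lem-scales} to the rescaled versions of this event, with $\ep\le r_{2k}$. Let $z$ be a nearest grid point to $x$. Before leaving $B_{r_k}(x)$, the diffusion hits each circle $\partial B_{3r_j}(z)$, $j\in(k,2k]$. If $j$ satisfies \eqref{eq-good}, then with conditional probability at least $c(L)$ it next spends time at least $r_j^{2+\gamma^2/2}/(2L)$ in $\A_{r_j,5r_j}(z)$. Hence
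\[
P^\ep_x\big[\tau_{B_{r_k}(x)}<r_{2k}^{2+\gamma^2/2}/(2L)\big]\le(1-c(L))^{0.99k}.
\]
Take $k$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-diff}]
For $\lambda\ge0$ and $g\in C(\overline D)$, let $U^\ep_\lambda g$ be the resolvent of $Y^\ep$ killed on exiting $D$. It minimizes
\[
\en_{\sigma_\ep}(u;\C)+\lambda\int u^2\,dm_\ep-2\int gu\,dm_\ep
\]
among functions vanishing off $D$.

Work along a convergent sequence, and first consider a further, possibly random, subsequence on which $\Xi_\ep$ is bounded. Then $U^\ep_\lambda g$ has bounded supremum norm and bounded energy. By Lemma~\ref{lem-upper}, on $B_r(x)\cap D$ it differs by $O(r^\beta)$ from the harmonic function with the same boundary values. Lemma~\ref{lem-decay}(b) and (c) therefore show that it is equicontinuous on $\overline D$.

Since $m_\ep\to m$ weakly and $\sigma_\ep\to\Gamma$, any limit point is the unique minimizer $U_\lambda g$ of
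\[
\en(u)+\lambda\int u^2\,dm-2\int gu\,dm
\]
among $u\in\D$ vanishing off $D$.

It follows that $U^\ep_\lambda g\to U_\lambda g$ uniformly, in probability. Indeed, otherwise the tightness of $\Xi_\ep$ would give, with positive probability, a subsequence on which $\Xi_\ep$ is bounded and the distance between the two functions stays bounded below. The case $\lambda=0$, $g=1$ gives convergence of the mean exit time, and Lemma~\ref{lem-lower} shows that the limit is positive.

The operators $U_\lambda$, $\lambda>0$, form a sub-Markovian resolvent on $C_0(D)$ which is symmetric with respect to $m$. For $g\in C_0(D)$ with modulus of continuity $\omega$,
\[
|\lambda U^\ep_\lambda g(x)-g(x)|\le\omega(r)+2\|g\|_\infty\big(P^\ep_x[\tau_{B_r(x)}\le t]+e^{-\lambda t}\big).
\]
By Lemma~\ref{lem-lower}, a.s.\ $\lambda U_\lambda g\to g$ uniformly as $\lambda\to\infty$. So $U_\lambda$ is the resolvent of a Feller process $Y$.

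Every sequence $\ep\to0$ has a subsequence along which the resolvents converge strongly a.s. Strong convergence of Feller resolvents to a Feller resolvent implies convergence of the semigroups, and convergence in law of the processes in the Skorokhod topology \cite[Theorem 19.25]{Kal}. The approximating paths are continuous in the one-point compactification of $D$. Hence so are the paths of $Y$, and the convergence holds in the local uniform topology.
\end{proof}

\end{document}
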